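\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\qed}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Frozen planet orbits and narrow resonances of helium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a frozen planet orbit of the classical helium atom gives rise to infinite series of narrow resonances of the quantum helium atom. Their energies obey the triple Rydberg formula predicted by physicists around 1990. The result concerns the Coulomb Hamiltonian with nuclear charge $2$ in three dimensions, and it assumes neither stability nor genericity. The proof has three parts. We estimate the rotation numbers of the orbit well enough to exclude rational relations of order up to $12$. We then construct quasimodes which pass through the collisions with the nucleus. Finally, we show that sufficiently accurate quasimodes force resonances of the three-body Hamiltonian, although its thresholds become dense in the semiclassical limit.
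\end{abstract}

\section{Introduction}\label{sec:intro}

{\em Frozen planet orbits} are periodic motions of the classical helium atom along a single ray from the nucleus. One electron bounces off the nucleus, and the other one hovers further out, where attraction and repulsion balance on average. The interest in these orbits comes from quantum mechanics. Richter and Wintgen found numerically a stable orbit of this kind and computed long-lived doubly excited states of helium attached to it~\cite{RW}. Semiclassical quantization of the orbit predicts that their energies are close to
\begin{equation}\label{eq:rydberg}
 -\frac{S^2}{\nu_n^2},\qquad \nu_n:=n+\tfrac12+(2k+1)\gamma_1+(l+\tfrac12)\gamma_2 ,
\end{equation}
see~\cite{RBWS,TRR}. In this {\em triple Rydberg formula} $n,k,l\in\N_0$ are quantum numbers, $2\pi S$ is the action of the orbit at energy $-1$, and $\gamma_1,\gamma_2$ are its transverse and longitudinal rotation numbers. Numerically $S\approx1.4915$, $\gamma_1\approx0.4616$ and $\gamma_2\approx0.0677$.

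The mathematical work on frozen planets has so far been on the classical side. Cieliebak, Frauenfelder and Volkov proved their existence~\cite{CFV1} and showed that the integral count of the normalized simple symmetric ones is one~\cite{CFV2}. Other existence proofs are due to Zhao~\cite{Zhao} and to Baranzini, Canneori and Terracini~\cite{BCT}. In this paper we take the step from the orbit to the spectrum. We know of no earlier rigorous derivation of resonances of helium from one of its periodic orbits.

Consider on $L^2(\R^3\times\R^3)$ the helium Hamiltonian
$$
 H=-\tfrac12\Delta+V,\qquad V=-\frac2{r_1}-\frac2{r_2}+\frac1{r_{12}},\qquad r_i=|x_i|,\quad r_{12}=|x_1-x_2| .
$$
We call a function an {\em S-function} if it is invariant under simultaneous rotations of $x_1$ and $x_2$. Let $H^\pm$ be the restriction of $H$ to the S-functions which are even, respectively odd, under exchange of the electrons. The negative {\em thresholds} of $H$ are the numbers $-2/N^2$, $N\in\N$. Matrix elements of the resolvent between analytic vectors continue meromorphically from the upper half plane across each gap between thresholds. Their poles are the {\em resonances}, that is, the discrete eigenvalues of the complex dilated Hamiltonian~\cite{BC,Hunziker}. From now on $S,\gamma_1,\gamma_2$ refer to the orbit of Theorem C below. Our main result is the following (see Section~\ref{sec:final}).
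\medskip

\noindent\textbf{Theorem A: }{\it Fix $k,l\in\N_0$ and a sign $\pm$. There are real numbers
$$
 E_n=-\frac{S^2}{\nu_n^2}+O(n^{-4})
$$
such that, for each large $n$ satisfying
\begin{equation}\label{eq:good}
 {\rm dist}\bigl(\sqrt2\,\nu_n/S,\ \Z\bigr)\ge 1/\log n,
\end{equation}
the operator $H^\pm$ has a resonance $z_n$ with
$$
 |z_n-E_n|\le C\,n^{-5}(\log n)^{3/2}.
$$
Condition~\eqref{eq:good} holds on a set of integers of lower density at least $10/11$, and of density $1$ if $\sqrt2/S$ is irrational.}
\medskip

Consecutive levels in~\eqref{eq:rydberg} are of order $n^{-3}$ apart, and so are the nearby thresholds. Thus the formula is accurate to a fraction $O(1/n)$ of the level spacing, and the widths $2|\im z_n|$ are smaller than the spacing by almost two powers of $n$. Condition~\eqref{eq:good} keeps $E_n$ away from the thresholds. The resonance $z_n$ is tied to the orbit by the fact that it is a pole of $\la(H-z)^{-1}\Psi_n,\Psi_n\ra$ for the following states, which exist for all large $n$ (see Theorem~\ref{thm:quasi}).
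\medskip

\noindent\textbf{Theorem B: }{\it There are normalized S-functions $\Psi_n$ of the given parity with
$$
 \|(H-E_n)\Psi_n\|=O(n^{-17/2}).
$$
After rescaling lengths by $|E_n|$, and up to exchange of the electrons, the distribution of $(r_1,r_2,r_{12})$ in the state $\Psi_n$ converges to its time average along the frozen planet orbit.}
\medskip

The classical period at energy $E_n$ is of order $n^3$. By Duhamel's formula, $\Psi_n$ therefore survives for $o(n^{11/2})$ periods.

The states $\Psi_n$ are Gaussian beams, in the spirit of Ralston~\cite{Ralston}, which we correct by a quantum Birkhoff normal form as in Guillemin~\cite{Guillemin}. The new difficulty is that the orbit runs into the singularity of $V$. We remove it by combining the perimetric coordinates and Laguerre expansion of Pekeris~\cite{Pekeris} with a one-dimensional version of the compactification of momentum space due to Fock and Moser~\cite{Moser}. For the semiclassical analysis of Coulomb collisions of a single particle see~\cite{CJK,Lohr}.

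The normal form needs information on the rotation numbers (see Theorem~\ref{thm:rot}).
\medskip

\noindent\textbf{Theorem C: }{\it There is a simple symmetric frozen planet orbit with
$$
 1.45<S<1.56,\qquad 0<\gamma_2<\tfrac1{12},\qquad \gamma_2<1-2\gamma_1<\tfrac43\gamma_2 .
$$
Consequently $2k_1\gamma_1+k_2\gamma_2\notin\Z$ for all integers $k_1,k_2$ with $0<2|k_1|+|k_2|\le12$.}
\medskip

Since $2\gamma_1+\gamma_2\approx0.991$, the orbit is close to a relation of order three, and the estimates have to be rather precise. They reduce to inequalities between explicit functions of one variable. No numerical integration is used.

The last ingredient turns quasimodes into resonances (see Theorem~\ref{thm:res}). For operators of one-body type this principle is due to Stefanov and Vodev~\cite{SV} and to Tang and Zworski~\cite{TZ}, whose function theoretic strategy we follow. Their results do not apply to helium: the interaction does not decay in all directions, and the semiclassical operator has thresholds at mutual distance of order $h$. Moreover, our quasimodes have only finite accuracy, so the loss in the argument must be explicit and small.
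\medskip

\noindent\textbf{Theorem D: }{\it Let $-1$ have distance at least $d\ge h^{3/2}$ from the thresholds of $P=-\frac{h^2}2\Delta+V$. An S-quasimode of $P$ at energy $-1$ with error $\delta\le h$ and uniformly bounded support forces a resonance within distance $C\delta h^{-3}d^{-1/2}\log(1/\delta)$ of $-1$, provided that this number is at most $d/C$.}
\medskip

\noindent\textbf{Remark: }If there is no relation $2k_1\gamma_1+k_2\gamma_2\in\Z$ with $0<2|k_1|+|k_2|<m$, then our proof gives the errors $n^{(3-m)/2}(\log n)^{3/2}$ in Theorem A and $n^{-2-m/2}$ in Theorem B. The theorems are the case $m=13$. Computations suggest that the widths are exponentially small~\cite{RW,RBWS}, which we do not prove. We also give no lower bound on the widths, and an embedded eigenvalue would count as a resonance.

\section{Perimetric regularization}\label{sec:peri}

The substitution $x\mapsto h^2x$ makes $H$ unitarily equivalent to $h^2P$, where $P=-\frac{h^2}2\Delta+V$. So the energy $-h^2$ of $H$ corresponds to the energy $-1$ of $P$. In this section we convert $P+1$ into a differential operator with analytic coefficients.

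\subsection{Perimetric coordinates}

An S-function depends only on the sides of the triangle $0,x_1,x_2$. We write
$$
 r_1=\xi_0+\xi_1,\quad r_2=\xi_0+\xi_2,\quad r_{12}=\xi_1+\xi_2,\qquad \Sigma:=\xi_0+\xi_1+\xi_2,\quad W:=r_1r_2r_{12}.
$$
Then $\xi$ ranges over $[0,\infty)^3$, and the volume element is a constant multiple of $W\,d\xi$. If $\phi$ is the angle of the triangle at $x_1$, then
$$
 |\nabla_{x_1}\psi|^2=\cos^2\tfrac\phi2\,|\psi_{r_1}+\psi_{r_{12}}|^2+\sin^2\tfrac\phi2\,|\psi_{r_1}-\psi_{r_{12}}|^2,
$$
where $r_1r_{12}\cos^2\frac\phi2=\Sigma\xi_1$ and $r_1r_{12}\sin^2\frac\phi2=\xi_0\xi_2$. Together with the same formula at $x_2$ this yields
$$
 W|\nabla\psi|^2=r_2\bigl(\Sigma\xi_1|\partial_1\psi|^2+\xi_0\xi_2|\partial_0\psi-\partial_2\psi|^2\bigr)+r_1\bigl(\Sigma\xi_2|\partial_2\psi|^2+\xi_0\xi_1|\partial_0\psi-\partial_1\psi|^2\bigr).
$$
Hence $Q:=W(P+1)$ has polynomial coefficients. Consider the operators
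$$
 A_j=\xi_j,\qquad B_j=-h^2\partial_j\xi_j\partial_j,\qquad C_j=-ih(\xi_j\partial_j+\tfrac12),
$$
with symbols $\xi_j$, $\xi_j\eta_j^2$ and $\xi_j\eta_j$. The principal symbol of $Q$ is
\begin{align}\label{eq:q}
 q={}&\tfrac12(r_1\xi_1+r_2\xi_2)B_0+\tfrac12(r_1\xi_0+r_2\Sigma)B_1+\tfrac12(r_2\xi_0+r_1\Sigma)B_2\notag\\
 &-r_1C_0C_1-r_2C_0C_2+W(V+1).
\end{align}
Commuting the derivatives into place shows more precisely that $Q$ is obtained from~\eqref{eq:q} by replacing $aB_j$ by $\frac12(aB_j+B_ja)$ and $aC_0C_j$ by $\frac12(C_0aC_j+C_jaC_0)$, and adding $h^2$ times a real polynomial in $A_0,A_1,A_2$.

\subsection{Removing the boundary}

We put $\xi_2=\frac12|w|^2$ with $w\in\R^2$ and work with radial functions of $w$. Then $A_2,B_2,C_2$ become the Weyl quantizations of $\frac12|w|^2$, $\frac12|\omega|^2$ and $\frac12w\cdot\omega$, where $\omega$ is the momentum dual to $w$.

In the variable $\xi_0$ we use the orthonormal Laguerre functions
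$$e_j=(-1)^j(2/h)^{1/2}e^{-\xi_0/h}L_j(2\xi_0/h).$$
They satisfy
$$
 (A_0+B_0)e_j=(2j+1)he_j,\qquad A_0e_j=\tfrac h2\bigl((j+1)e_{j+1}+(2j+1)e_j+je_{j-1}\bigr).
$$
On functions with $f(\theta+2\pi)=-f(\theta)$ we define the bounded map
$$
 \LL\Bigl(\sum_{j\in\Z}c_je^{i(j+1/2)\theta}\Bigr):=\sum_{j\ge0}c_je_j .
$$
Let $I$ be the momentum dual to $\theta$. By the formulas above and $[A_0,B_0]=2ihC_0$, the map $\LL$ intertwines the Weyl quantizations of
\begin{equation}\label{eq:circle}
 I(1+\cos\theta),\qquad I(1-\cos\theta),\qquad -I\sin\theta
\end{equation}
with $A_0,B_0,C_0$. Substituting these operators in the expression for $Q$, we obtain a formally symmetric differential operator $\hat Q$ in the variables $(\theta,\xi_1,w)$ with
$$
 Q\LL=\LL\hat Q .
$$
It is invariant under the orthogonal group acting on $w$. Since all products are symmetrized, its Weyl symbol is $q+O(h^2)$, with $q$ expressed in the new variables. This symbol is polynomial in all variables except $\theta$. The underlying classical substitution
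$$
 \xi_0=I(1+\cos\theta),\qquad \eta_0=-\tan(\theta/2)
$$
is symplectic, because $\eta_0\,d\xi_0=I\,d\theta-d(I\sin\theta)$.

\subsection{Frozen planet orbits as closed characteristics}\label{ss:Gamma}

Let $y>x>0$ be the positions of the outer and the inner electron on a ray, and put $b:=y-x$, $v:=-\dot x$, $p:=\dot y$. The equations of motion are
\begin{equation}\label{eq:newton}
 \dot v=G:=\frac2{x^2}+\frac1{b^2},\qquad \dot p=f:=\frac1{b^2}-\frac2{y^2}.
\end{equation}
A {\em simple symmetric frozen planet orbit} is a solution which starts from rest at $t=0$ and has its first collision $x(T)=0$ at a time with $p(T)=0$. By reflection it extends to an orbit of period $2T$. If its energy is $E$, then the virial identity gives its scaled action as
\begin{equation}\label{eq:S}
 S=\tfrac2\pi T|E|^{3/2}.
\end{equation}
Rescale such an orbit to $E=-1$. It lies in $\{w=\omega=0\}$ with $\xi_0=x$, $\xi_1=b$, $\eta_0=p-v$ and $\eta_1=p$. On $\{q=0\}$ and away from collisions, the Hamiltonian vector field of $q$ is $W$ times that of the atom. Since $\dot\eta_0=-2/x^2-2/y^2<0$, the angle $\theta$ increases from $0$ to $\pi$. At the collision we have $I=\frac x2(1+\eta_0^2)\to2$ and $\partial_Iq=y^2>0$. Using the time reversal $(\theta,\eta_1,\omega)\mapsto-(\theta,\eta_1,\omega)$, we obtain an analytic closed characteristic $\Gamma\subset\{q=0\}$ of the form
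$$
 I=I(\theta)>0,\qquad \xi_1=X(\theta)>0,\qquad \eta_1=Y(\theta),\qquad w=\omega=0 .
$$
Along $\Gamma$ we have
$$
 \Omega:=\partial_Iq>0,\qquad dt=W\,d\theta/\Omega,\qquad \oint (I+YX')\,d\theta=2\pi S .
$$

With $\theta$ as time, the linearized flow on $\{q=0\}$ along $\Gamma$ has a quadratic Hamiltonian $K(\theta)$. It equals $1/(2\Omega)$ times the Hessian of $q$ restricted to $\{\delta\theta=0,\ dq=0\}$. It splits into a system in the $(\delta\xi_1,\delta\eta_1)$-plane and two equal systems in the $(w_i,\omega_i)$-planes. We define $\gamma_2$ and $\gamma_1$, respectively, as their {\em rotation numbers}, that is, as the mean numbers of clockwise turns per period. These are real numbers, and not only residues modulo $1$.

\section{The rotation numbers}\label{sec:rot}

The goal of this section is the following result, which is Theorem C.

\begin{thm}\label{thm:rot}
There is a simple symmetric frozen planet orbit with $1.45<S<1.56$ such that $\gamma_2$ and $\beta:=1-2\gamma_1$ satisfy $0<\gamma_2<\frac1{12}$ and $\gamma_2<\beta<\frac43\gamma_2$. Moreover,
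\begin{equation}\label{eq:nonres}
 2k_1\gamma_1+k_2\gamma_2\notin\Z\qquad\text{for }0<2|k_1|+|k_2|<13 .
\end{equation}
\end{thm}

The idea is to compare both $(\pi\gamma_2)^2$ and $(\pi\beta)^2$ with one integral $D$ along the orbit. The elementary inequalities that we need are collected in Appendix~\ref{app}.

\subsection{Shooting}

Throughout this section we scale so that $x(0)=1$, and we put
$$
 z:=\frac xb,\quad s:=\frac xy=\frac z{1+z},\quad \Theta:=y^2f=z^2+2z-1,\quad F:=b^2f=1-\frac2{(1+z)^2},\quad d\tau:=\frac{dt}{b^2}.
$$
We consider the solutions of~\eqref{eq:newton} starting from rest with $z_0:=z(0)\in[0.58,0.61]$. Thus $y_0:=y(0)=1+1/z_0\ge2.639$. With $\zeta:=z/z_0$ we shall compare $d\tau$ with the measure
$$
 d\mu:=\frac2\pi\Bigl(1-\frac\zeta{12}\Bigr)\sqrt{\frac\zeta{1-\zeta}}\;d\zeta\qquad\text{on }[0,1].
$$

\begin{lemma}\label{lem:fall}
Each of these solutions reaches $x=0$ at a time $T\le\pi/4$. On $[0,T]$ the function $z$ decreases strictly, $|p|\le0.036\,v$, and $\max y\le1.014\min y$. Moreover,
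\begin{equation}\label{eq:dtau}
 |d\tau|=\tfrac\pi4z_0^{3/2}(\bar yg)^{-1/2}d\mu,\qquad \min y\le\bar y(\zeta)\le\max y,\quad 0.969\le g(\zeta)\le1.014 .
\end{equation}
\end{lemma}

\pf From~\eqref{eq:newton} we get
$$
 \frac{dz}{d\tau}=-(yv+xp),\qquad \frac{d^2z}{d\tau^2}=-y\Bigl(\frac2{z^2}+1+sF\Bigr)<0,
$$
so $z$ decreases. By Lemma~\ref{lem:ineq}(i) we have $|f/G|=z^2|F|/(2+z^2)\le0.036$, and therefore $|p|\le0.036\,v$. So the total variation of $y$ is at most $0.036$. Since $G\ge2/x^2$, we have $v^2\ge4(1/x-1)$ and $T\le\pi/4$.

Next we integrate the equation for $z$, using $0.92\le1+sF\le1.087$. This gives
$$
 \Bigl(\frac{dz}{d\tau}\Bigr)^2=4\bar y\Bigl(\frac1z-\frac1{z_0}\Bigr)(1+a\zeta),\qquad 0.154\le a(\zeta)\le0.203 .
$$
Now~\eqref{eq:dtau} follows from Lemma~\ref{lem:mu} with $g:=(1+a\zeta)(1-\zeta/12)^2$.\qed

Let $\tau_T$ be the total $\tau$-time. For a function $\varphi$ along the solution, let $\la\varphi\ra$ be its mean with respect to $\tau$, and put $[\varphi]:=\la z\varphi\ra/\la z\ra$. The values of the density in~\eqref{eq:dtau} differ by a factor of at most $1.031$. The covariance of two functions is at most a quarter of the product of their oscillations. Hence
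\begin{equation}\label{eq:gruss}
 \Bigl|\la\varphi\ra-\frac{\int\varphi\,d\mu}{\int d\mu}\Bigr|\le0.008\,{\rm osc}\,\varphi,\qquad
 \Bigl|[\varphi]-\frac{\int\varphi\zeta\,d\mu}{\int\zeta\,d\mu}\Bigr|\le0.008\,{\rm osc}\,\varphi .
\end{equation}
We have $p(T)=\tau_T\la F\ra=\tau_T\bigl(1-2\la(1+z)^{-2}\ra\bigr)$. The oscillation of $(1+z)^{-2}$ is below $0.615$. So~\eqref{eq:gruss} and Lemma~\ref{lem:mu} give $\la(1+z)^{-2}\ra>0.501$ for $z_0=0.58$, and $\la(1+z)^{-2}\ra<0.498$ for $z_0=0.61$. Since $p(T)$ depends continuously on $z_0$, it vanishes somewhere in between. {\em We fix such a value of $z_0$ for the rest of the paper.} For the resulting frozen planet orbit we define
$$
 D:=y_0\tau_T^2\la z\ra .
$$

\begin{lemma}\label{lem:bounds}
The orbit satisfies $1.45<S<1.56$ and the following estimates.
\begin{itemize}
\item[(a)] $p\ge0$, $\ y_0\le y\le1.0063\,y_0$, $\ p^2\le0.002$, $\ \int_0^Tp^2dt\le0.0464\,T^3/y_0^4$, and $\ T^2/y_0^3\le0.0336$.
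\item[(b)] $1\le 2T/(y_0^2\tau_T)\le1.013$, $\ \la z\ra\ge0.414$, $\ T^2/y_0^3\le0.62\,D$, and $\ D\le0.058$.
\item[(c)] $0.476\le[z]\le0.512$ and $\ 0.241\le[z^2]\le0.273$.
\end{itemize}
\end{lemma}

\pf (a) The force $f$ changes sign exactly once, from plus to minus, and $p(0)=p(T)=0$. So $p\ge0$ and $y\ge y_0$. From $-1\le\Theta\le0.593$ we get
$$0\le y_0^2p\le\min(0.593\,t,\ T-t).$$
The right hand side is a triangle of height at most $0.373\,T$. Since $T^2/y_0^3\le(\pi/4)^2/2.639^3\le0.0336$, all claims follow.

(b) We have $\la(1+z)^{-2}\ra=\frac12$ and $T=\int y^2(1+z)^{-2}d\tau$. This gives the first claim, and Jensen's inequality gives $\la z\ra\ge\sqrt2-1$. The third claim follows from these two. By~\eqref{eq:dtau} and Lemma~\ref{lem:mu},
$$D\le(\pi/4)^2z_0^4\cdot\tfrac{15}{16}\cdot\tfrac{67}{96}\,/\,0.969\le0.058 .$$

(c) By~\eqref{eq:gruss} and Lemma~\ref{lem:mu}, the number $[\zeta]$ is within $0.008$ of $445/536$, and $[\zeta^2]$ is within $0.008$ of $777/1072$.

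Finally, $y_0z_0=1+z_0$ and $(1+z_0)|E|=2+3z_0-z_0^2$. So~\eqref{eq:S}, \eqref{eq:dtau}, (a) and (b) show that $S$ equals $\frac{15}{64}(2+3z_0-z_0^2)^{3/2}$ times a factor between $0.989$ and $1.03$. The former number lies between $1.471$ and $1.508$.\qed

\subsection{A comparison lemma}

The following lemma is a two-sided version of Lyapunov's stability criterion.

\begin{lemma}\label{lem:lyap}
Consider a system
\begin{equation}\label{eq:planar}
 \dot u_1=eu_1+\alpha u_2,\qquad \dot u_2=-\kappa u_1-eu_2
\end{equation}
with continuous $2T$-periodic coefficients, where $e$ is odd and $\alpha,\kappa$ are even and nonnegative. Put $\mathcal E(t):=\int_0^te$, and suppose that
$$
 \JJ:=\int_0^T\alpha\exp(-2\mathcal E)\,dt\int_0^T\kappa\exp(2\mathcal E)\,dt\ \in(0,1).
$$
Then the rotation number $\gamma$ lies in $(0,\frac12)$ and satisfies $\sin^2\pi\gamma\le\JJ\le\tan^2\pi\gamma$.
\end{lemma}

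\pf After the periodic substitution $(u_1,u_2)\mapsto(u_1\exp(-\mathcal E),u_2\exp\mathcal E)$ we may assume $e=0$. Let $(m_{ij}(t))$ be the fundamental matrix, with all integrals below taken over $[0,T]$. As long as $m_{11},m_{22}>0$, these two entries are at most $1$, and
$$0\le m_{12}\le\textstyle\int\alpha,\qquad 0\le-m_{21}\le\int\kappa .$$
This implies $m_{11},m_{22}\ge1-\JJ$, so these inequalities hold on all of $[0,T]$. Furthermore, the derivative of $m_{12}/m_{22}$ is at least $\alpha$, and that of $-m_{21}/m_{11}$ is at least $\kappa$. At $t=T$ we thus have
$$
 -m_{12}m_{21}\le\JJ\le-\frac{m_{12}m_{21}}{m_{11}m_{22}} .
$$
By reversibility, half the trace of the monodromy equals $m_{11}m_{22}+m_{12}m_{21}=1+2m_{12}m_{21}\in(-1,1)$. The solution through $(1,0)$ at $t=0$ turns clockwise and has $u_1>0$ on $[-T,T]$. Therefore $0<\gamma<\frac12$, $\sin^2\pi\gamma=-m_{12}m_{21}$ and $\cos^2\pi\gamma=m_{11}m_{22}$.\qed

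\subsection{The longitudinal rotation number}

\begin{lemma}\label{lem:long}
We have $0<\gamma_2<\frac12$, $\ \sin^2\pi\gamma_2\le D$, and $\ \tan^2\pi\gamma_2\ge0.74\,D$.
\end{lemma}

\pf For $\lambda\in[0,1]$, the level sets of $\lambda p-v$ in the collinear energy surface are transverse to the orbit. They carry the symplectic coordinates $(y-\lambda x,p)$. This remains true at the collision, because there $1/(\lambda p-v)$ is a smooth function with differential $d\theta/2$. For $\lambda=1$ these are the sections and coordinates which define $\gamma_2$. By homotopy, we may compute $\gamma_2$ with $\lambda=0$.

So let $(u_1,u_2)=(\delta y,\delta p)$ be a variation at fixed energy and fixed $v$. Then $\delta x=(fu_1-pu_2)/G$. In the time $t$, the linearized system has as its Hamiltonian half the restricted Hessian of the energy,
$$
 \frac12u_2^2+\frac{(u_1-\delta x)^2}{b^3}-\frac{2\,\delta x^2}{x^3}-\frac{2u_1^2}{y^3} .
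$$
We have $4/x^3-2/b^3=x\Lambda G^2$ with $\Lambda:=2(2-z^3)/(2+z^2)^2$, and $2/b^3-4/y^3=2f/y+2s/b^3$. So the system has the form~\eqref{eq:planar} with
$$
 \alpha=1-x\Lambda p^2,\qquad e=\frac{\epsilon p}y,\qquad \kappa=\frac{2f}y+\frac{2s}{b^3}\,\rho,\qquad\rho:=1-\rho_1-\rho_2,
$$
where
\begin{equation}\label{eq:rho}
 \epsilon:=\frac{2z^2(1+z)}{2+z^2}+\frac{z\Theta\Lambda}{1+z},\qquad \rho_1:=\frac{2z\Theta}{(1+z)(2+z^2)},\qquad \rho_2:=\frac{\Theta^2\Lambda}{2(1+z)^3}.
\end{equation}
The periodic shear $u_2\mapsto u_2+(2p/y)u_1$ preserves the rotation number and $\alpha$. It replaces $e$ and $\kappa$ by
$$
 \hat e=(\epsilon-2\alpha)\frac py,\qquad \hat\kappa=\frac{2s}{b^3}\,\rho+(2+4\alpha-4\epsilon)\frac{p^2}{y^2}.
$$
By Lemma~\ref{lem:bounds}(a) and Lemma~\ref{lem:ineq}, we have $0.998\le\alpha\le1$, $\rho>0$, $0\le2+4\alpha-4\epsilon\le6.5$ and $-2.125\le\epsilon-2\alpha\le0$. In particular $\hat\kappa\ge0$, and for the primitive $\mathcal E$ of $\hat e$ we get
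$$1\le\exp(-2\mathcal E)\le1.0063^{4.25}\le1.028 .$$
Lemma~\ref{lem:bounds} gives $[\Theta]\ge0.193$, so Lemma~\ref{lem:ineq}(iii) yields
$$
 0.77\le1-0.32\cdot0.512-\frac{0.026}{0.414}\le[\rho]\le1-0.269\cdot0.193\le0.949 .
$$
Since $2sb^{-3}dt=2zy^{-1}d\tau$, the number $T\int_0^T2sb^{-3}\rho\,dt$ lies between $[\rho]D/1.0063$ and $1.013[\rho]D$. The remaining part of $T\int_0^T\hat\kappa\,dt$ is nonnegative and at most
$$6.5\cdot0.0464\,(T^2/y_0^3)^2\le0.302\cdot0.0336\cdot0.62\,D\le0.0063\,D .$$
Altogether,
$$
 0.74\,D\le\frac{0.998\cdot0.77}{1.028\cdot1.0063}\,D\le\JJ\le1.028\,(1.013\cdot0.949+0.0063)\,D\le D,
$$
and Lemma~\ref{lem:lyap} applies.\qed

\subsection{The transverse rotation number}

\begin{lemma}\label{lem:trans}
We have $0<\beta<1$, $\ 4\sin^2\frac{\pi\beta}2\le1.22\,D$, and $\ 4\tan^2\frac{\pi\beta}2\ge1.05\,D$.
\end{lemma}

\pf {\bf Step 1. }Consider planar motions with total angular momentum zero. Let $\phi$ be the signed angle between the electrons and $\ell$ its conjugate momentum. Since $r_{12}^2=b^2+xy\phi^2+O(\phi^4)$, the linearized equations are
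$$
 \dot\phi=(x^{-2}+y^{-2})\,\ell,\qquad\dot\ell=c\phi,\qquad c:=xy/b^3 .
$$
The function $U:=(v-p)/2$ satisfies $\dot U=x^{-2}+y^{-2}$. Hence $(u_1,u_2):=(\ell,\phi-U\ell)$ solves~\eqref{eq:planar} with
$$\alpha=c,\qquad e=cU,\qquad \kappa=cU^2 .$$
These coefficients extend continuously through the collision. Let us estimate $\JJ$.

Put $\Phi(t):=\int_t^TcU\,dt$. We have $\frac d{dt}z^2=-2c(v+sp)$ and $0.95\le(v-p)/(v+sp)\le1$. Therefore
$$0.475\,z^2\le2\Phi\le z^2/2 .$$
Now $\JJ=\JJ_1\JJ_2$, where
\begin{align*}
 \JJ_1&=\int_0^Tc\exp(2\Phi)\,dt=\int yz\exp(2\Phi)\,d\tau,\\
 \JJ_2&=\int_0^TcU^2\exp(-2\Phi)\,dt=\frac12\int_0^T\bigl(1-\exp(-2\Phi)\bigr)\dot U\,dt=\frac12\int\bigl(1-\exp(-2\Phi)\bigr)\frac{1+s^2}{z^2}\,d\tau .
\end{align*}
The boundary terms in the integration by parts vanish, because $U(0)=0$ and $Uz^2\to0$ at the collision. By Lemmas~\ref{lem:bounds} and~\ref{lem:ineq}(iv),
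$$
 1+0.475\cdot0.241\le\frac{\JJ_1}{y_0\tau_T\la z\ra}\le1.0063\,(1+0.55\cdot0.273),\qquad 0.95\le\frac{4\JJ_2}{\tau_T}\le1.051 .
$$
Hence $1.05\,D\le4\JJ\le1.22\,D$. In view of Lemma~\ref{lem:lyap}, it remains to show that the rotation number $\gamma$ of this system equals $\beta/2$.

{\bf Step 2. }We return to the scale $E=-1$ and the time $\theta$. Then $x=2I\cos^2\frac\theta2$ and $U=\frac12\tan\frac\theta2$, so the system for $(u_1,u_2)$ is analytic in $\theta$. Since $\xi_2=xy\phi^2/(4b)+O(\phi^4)$, the corresponding variation of $w_1$ for $|\theta|<\pi$ is
$$
 w_1=\sqrt{\frac{xy}{2b}}\;\phi=\sqrt{\frac{Iy}b}\,\Bigl(u_2\cos\frac\theta2+\frac{u_1}2\sin\frac\theta2\Bigr).
$$
By analyticity, the right hand side describes the variation of $w_1$ for all $\theta$. Write $(u_1/2,u_2)$ as a positive multiple of $(\cos\chi,-\sin\chi)$. Then $w_1$ is a positive multiple of $\sin(\theta/2-\chi)$, and $\chi$ grows by $2\pi\gamma$ per period on average. At a zero of $w_1$ the vector $(u_1,u_2)$ is stationary, so $\theta/2-\chi$ is increasing there. Thus $w_1$ has on average $1-2\gamma$ zeros per period.

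On the other hand, $\partial_{\omega_1}^2q=(x^2+y^2)/2>0$ along $\Gamma$. So the linearized flow crosses $\{w_1=0\}$ clockwise, and the mean number of zeros is $2\gamma_1$. Hence $2\gamma=1-2\gamma_1=\beta$.\qed

\noindent\textbf{Proof of Theorem~\ref{thm:rot}: }Since $D\le0.058$, Lemmas~\ref{lem:long} and~\ref{lem:trans} give
\begin{gather*}
 0.847\sqrt D\le\arctan\sqrt{0.74D}\le\pi\gamma_2\le\arcsin\sqrt D\le1.01\sqrt D<\pi/12,\\
 1.019\sqrt D\le2\arctan\bigl(\tfrac12\sqrt{1.05D}\bigr)\le\pi\beta\le2\arcsin\bigl(\tfrac12\sqrt{1.22D}\bigr)\le1.115\sqrt D .
\end{gather*}
So $1<\beta/\gamma_2<4/3$. Suppose that $2k_1\gamma_1+k_2\gamma_2\in\Z$ with $0<2|k_1|+|k_2|\le12$. Then the integer $k_2\gamma_2-k_1\beta$ has absolute value at most $12\gamma_2<1$, so it vanishes. Thus $1<k_2/k_1<4/3$. This forces $|k_1|\ge4$ and $|k_2|\ge5$, a contradiction.\qed

\section{Quasimodes}\label{sec:quasi}

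In this section the orbit has energy $-1$, and $k,l\in\N_0$ are fixed.

\begin{thm}\label{thm:quasi}
Let $m\ge13$ be an integer such that~\eqref{eq:nonres} holds with $m$ in place of $13$. Then there are a constant $R_0$, numbers $h_n$ with $S/h_n=\nu_n+O(1/n)$, and normalized S-functions $\psi_n\in H^2(\R^6)$ supported in $\{r_2<r_1\le R_0\}$, such that for $h=h_n$
$$
 \|(P+1)\psi_n\|=O(h^{m/2}).
$$
For each continuous function $\varphi$ of $(r_1,r_2,r_{12})$ we have $\int\varphi|\psi_n|^2\to\frac1T\int_0^T\varphi(y,x,b)\,dt$.
\end{thm}

\subsection{Beams along $\Gamma$}

We write $D_\theta=-i\partial_\theta$, and similarly for the other variables. Suppose that $\lambda=\lambda(h)$ is real and bounded, and that
\begin{equation}\label{eq:BS}
 S/h+\lambda\in\tfrac12+\Z .
\end{equation}
An {\em amplitude} is a family of smooth functions $a(\theta,u,w)$ on $\R\times\R\times\R^2$ with the following properties. It is radial in $w$ and satisfies $a(\theta+2\pi)=e^{2\pi i\lambda}a(\theta)$. Moreover, $a$ and each of its $\theta$-derivatives are bounded in the Schwartz space of $(u,w)$, uniformly in $\theta$ and $h$. The associated {\em beam} is
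$$
 \BB a:=h^{-3/4}e^{i\Phi/h}\,a\Bigl(\theta,\frac{\xi_1-X(\theta)}{\sqrt h},\frac w{\sqrt h}\Bigr),\qquad
 \Phi:=\int_0^\theta(I+YX')\,d\theta+Y(\theta)\bigl(\xi_1-X(\theta)\bigr).
$$
By~\eqref{eq:BS} it is antiperiodic in $\theta$. The map $\BB$ preserves $L^2$-norms. It transforms the operators $\xi_1$, $hD_{\xi_1}$, $w$, $hD_w$ and $hD_\theta$ into
\begin{equation}\label{eq:subst}
 X+\sqrt h\,u,\quad Y+\sqrt h\,D_u,\quad\sqrt h\,w,\quad\sqrt h\,D_w,\quad I+\sqrt h\,(Y'u-X'D_u)+hD_\theta .
\end{equation}
We regard $\LL\BB a$ as a smooth function on the closed octant $\xi\in[0,\infty)^3$.

\begin{lemma}\label{lem:beam}
There are a constant $c_0>0$ and a compactly supported smooth cutoff $\chi$ on the closed octant, with $\xi_1\ge c_0\geq2\xi_2$ on its support, such that the following holds for each amplitude $a$.
\begin{itemize}
\item[(a)] $(1-\chi)\LL\BB a$ and all its derivatives are $O(h^\infty)$, uniformly and in $L^2$ with any polynomial weight. Moreover, $\sup|\LL\BB a|=O(h^{-3})$.
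\item[(b)] For each polynomial $\varphi(\xi)$ we have, with a universal constant $c_1>0$,
$$\int\varphi\,|\LL\BB a|^2d\xi=c_1\int_0^{2\pi}\varphi|_\Gamma\,\|a(\theta)\|^2d\theta+O(\sqrt h).$$
\item[(c)] If $a$ vanishes in a fixed neighbourhood of $\theta=\pi$, then $\int\chi^2|\LL\BB a|^2W^{-1}d\xi=O(1)$.
\end{itemize}
\end{lemma}

\pf Let $c_j$ be the Fourier coefficients of $\BB a$ in $\theta$. If $h(j+\frac12)$ lies outside a fixed neighbourhood of the range of the positive function $I(\theta)$, then integration by parts gives $c_j=O((h/(1+|j|))^\infty)$ in all Schwartz seminorms. So only the modes $0\le j\le C/h$ matter. In particular, $\LL$ is a multiple of an isometry on beams up to $O(h^\infty)$, and (b) follows from~\eqref{eq:circle} and~\eqref{eq:subst}.

Cauchy's estimate for the generating function of the Laguerre polynomials, on the circle of radius $\frac12$, gives $|L_j(t)|\le2^{j+1}e^{t/3}$ for $t\ge0$. Together with $L_j'=-\sum_{i<j}L_i$, this shows that the modes $j\le C/h$ and their derivatives are exponentially small for $\xi_0\ge C'$. The localization near $\xi_1=X(\theta)$, $\xi_2=0$ follows from the decay of $a$. The bound on the supremum follows from $|e_j|\le(2/h)^{1/2}$ and $\sum|c_j|=O(h^{-7/4})$. This proves (a).

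For (c), let $\hat A_0$ be the quantization of $I(1+\cos\theta)$. On amplitudes it acts as multiplication by $I(\theta)(1+\cos\theta)$, plus $\sqrt h$ times a differential operator. The first term has a positive lower bound on the support of $a$. A finite Neumann series therefore gives amplitudes $a',a''$ with
$$\LL\BB a=\xi_0\,\LL\BB a'+h^3\LL\BB a''.$$
On the support of $\chi$ we have $W\ge c_0^2(\xi_0+\xi_2)$. So $\xi_0^2/W$ is bounded and $1/W$ is integrable there, and (c) follows from (a) and (b).\qed

\subsection{The normal form}

We give weight $1$ to $u,w,D_u,D_w$ and weight $2$ to $D_\theta$. Consider the differential operators which are polynomial in these, have smooth $2\pi$-periodic coefficients in $\theta$, are formally symmetric, and are invariant under the orthogonal group acting on $w$. Let $\mathcal W_j$ consist of those whose monomials have weight at most $j$ and congruent to $j$ modulo $2$. Then $i[\mathcal W_j,\mathcal W_{j'}]\subset\mathcal W_{j+j'-2}$.

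By~\eqref{eq:subst}, we have $\hat Q\BB=\BB\sum_jh^{j/2}Q_j$ with a finite sum and $Q_j\in\mathcal W_j$. Here $Q_0=0$ because $q|_\Gamma=0$, and $Q_1=0$ by Hamilton's equations. Since $\hat Q$ has no subprincipal term,
$$
 Q_2=\Omega^{1/2}\bigl(D_\theta+K^{\rm Weyl}(\theta)\bigr)\Omega^{1/2},
$$
with the quadratic Hamiltonian $K$ of Section~\ref{ss:Gamma}.

By Theorem~\ref{thm:rot}, neither $\gamma_1$ nor $\gamma_2$ lies in $\frac12\Z$. So each of the planar systems is elliptic. By Floquet theory, a contractible loop in $SL(2,\R)$ conjugates it to the uniform rotation with the same rotation number. We use the same loop for $w_1$ and $w_2$. Being contractible, these loops lift to a $2\pi$-periodic family $M(\theta)$ of metaplectic operators, which preserves amplitudes and the classes $\mathcal W_j$. We obtain
\begin{equation}\label{eq:L}
 \hat Q\,\BB\,\Omega^{-1/2}M=h\,\BB\,\Omega^{1/2}M\,L,\qquad L=L_0+\sum_{j\ge1}h^{j/2}L_j,\qquad L_j\in\mathcal W_{j+2},
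\end{equation}
where
$$
 L_0=D_\theta+\tfrac12\gamma_2(u^2+D_u^2)+\tfrac12\gamma_1(|w|^2+|D_w|^2).
$$

\begin{lemma}\label{lem:nf}
There is an analytic function $\lambda(h)=-(2k+1)\gamma_1-(l+\frac12)\gamma_2+O(h)$ with the following property. For the small $h$ satisfying~\eqref{eq:BS} there are amplitudes $a,g_1,g_2$ with $\|a(\theta)\|=1+O(\sqrt h)$ and
$$
 La=h^{m/2-1}\bigl(g_1+h^3g_2\bigr),
$$
where $g_1$ vanishes in a fixed neighbourhood of $\theta=\pi$.
\end{lemma}

\pf Write Weyl symbols as sums of monomials in the symbol of $D_\theta$ and in the complex coordinates of the oscillators. On the coefficient of such a monomial, the commutator with $L_0$ acts as $D_\theta+2k_1\gamma_1+k_2\gamma_2$. Here $k_2$ and $2k_1$ are the differences between the numbers of creation and annihilation factors in $u$ and in $w$. The latter difference is even, by the symmetry $w\mapsto-w$. In $\mathcal W_{j+2}$ we have $2|k_1|+|k_2|\le j+2$.

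For $j\le m-3$, the hypothesis makes this operator invertible on periodic functions, unless $k_1=k_2=0$. In that case its image consists of the functions of mean zero. So successive formal conjugations by $\exp(ih^{j/2}G_j)$, with suitable $G_j\in\mathcal W_{j+2}$, give
$$
 L\,\mathcal U=\mathcal U\Bigl(L_0+\sum_{j=1}^{m-3}h^{j/2}N_j\Bigr)+O(h^{m/2-1}).
$$
Here $\mathcal U=1+O(\sqrt h)$ is the product of the exponentials, truncated after the order $h^{(m-3)/2}$. The identity is an exact one between polynomials in $\sqrt h$ whose coefficients are differential operators. The $N_j\in\mathcal W_{j+2}$ are independent of $\theta$ and commute with both oscillators. They vanish for odd $j$ by parity.

Let $\varphi_{kl}$ be the normalized product of the $l$-th Hermite function in $u$ and the $k$-th radial oscillator eigenfunction in $w$. Among the functions radial in $w$, the joint eigenspaces of the two oscillators are one-dimensional. So $N_j$ acts on $e^{i\lambda\theta}\varphi_{kl}$ as multiplication by a real polynomial $n_j(\lambda)$. We define $\lambda(h)$ by solving
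$$
 \lambda+(2k+1)\gamma_1+(l+\tfrac12)\gamma_2+\sum_{j\ {\rm even}}h^{j/2}n_j(\lambda)=0
$$
with the implicit function theorem. Then $a:=\mathcal Ue^{i\lambda\theta}\varphi_{kl}$ satisfies $La=h^{m/2-1}g$ for an amplitude $g$.

It remains to move the error away from the collision. Near $\theta=\pi$ we solve $L_0a'=-g$ by Duhamel's formula. We add $h^{m/2-1}\chi_1(\theta)a'$ to $a$, where $\chi_1$ is a cutoff equal to $1$ near $\pi$, and extend this correction with the multiplier $e^{2\pi i\lambda}$. The new error is $h^{m/2-1}(g'+\sqrt h\,g'')$, where $g'$ vanishes near $\pi$. We repeat this step with $g''$. Six steps in total prove the lemma.\qed

\noindent\textbf{Proof of Theorem~\ref{thm:quasi}: }For large $n$, the equation $S/h+\lambda(h)=n+\frac12$ has a unique small solution $h_n$, and $S/h_n=\nu_n+O(1/n)$. With $a$ from Lemma~\ref{lem:nf} we set
$$
 \psi:=\chi\,\LL\BB\,\Omega^{-1/2}Ma .
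$$
This is a smooth function of $(r_1,r_2,r_{12})$. Its support is compact, and there $r_1$, $r_{12}$ and $r_1-r_2$ are bounded away from zero. As a function on $\R^6$ it has second derivatives of size $O(1/r_2)$, so it belongs to $H^2(\R^6)$. Up to a constant factor,
$$
 \|(P+1)\psi\|^2=\int|Q\psi|^2\,W^{-1}d\xi .
$$
By~\eqref{eq:L} and Lemma~\ref{lem:nf}, the function $Q\psi$ is the sum of $h^{m/2}\chi\LL\BB\,\Omega^{1/2}M(g_1+h^3g_2)$ and a commutator with $\chi$. Lemma~\ref{lem:beam}(c) handles $g_1$. Lemma~\ref{lem:beam}(a) and the integrability of $1/W$ handle $g_2$ and the commutator. Hence $\|(P+1)\psi\|=O(h^{m/2})$.

Finally, Lemma~\ref{lem:beam}(a) and (b) give, for each polynomial $\varphi$,
$$
 \int\varphi|\psi|^2W\,d\xi\longrightarrow c_1\oint\varphi\,W\,\frac{d\theta}\Omega=c_1\oint\varphi\,dt .
$$
So $\|\psi\|$ converges to a positive number, and we let $\psi_n:=\psi/\|\psi\|$. Since the supports are uniformly bounded, the convergence extends to continuous $\varphi$.\qed

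\section{From quasimodes to resonances}\label{sec:res}

In this section all operators act on S-functions. The following theorem is the precise form of Theorem D.

\begin{thm}\label{thm:res}
For each $R_0\ge10$ there is a constant $C$ such that the following holds for $h\le1/C$. Suppose that $-1$ has distance at least $d\ge h^{3/2}$ from all thresholds $-2/(hN)^2$ of $P$. Let $\psi\in H^2(\R^6)$ be a normalized even or odd S-function, supported in $\{r_1,r_2\le R_0\}$, with $\|(P+1)\psi\|\le\delta\le h$. If
$$
 \varrho:=C\delta h^{-3}d^{-1/2}\log(1/\delta)\le d/C,
$$
then the meromorphic continuation of $\la(P-z)^{-1}\psi,\psi\ra$ from the upper half plane has a pole in the disc $|z+1|\le\varrho$. This pole is a resonance of $P$ of the same parity as $\psi$.
\end{thm}

The spacing of the thresholds forces $d\le Ch$. We will use a small constant $\eps>0$ and the radius
$$R:=\eps^{-2}d^{-1}.$$
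Constants called $C$ do not depend on $\eps$ until $\eps$ has been fixed.

\subsection{A slowly increasing complex distortion}

Choose a smooth nondecreasing function $\alpha(r)$ which vanishes for $r\le R_0$, equals $1$ for $r\ge R$, and satisfies
$$
 \alpha\le 2r/R,\qquad \alpha\ge r/R\ \text{ on }[2R_0,R],\qquad \alpha'+r|\alpha''|\le C/R .
$$
The vector field $\mathcal X(x):=\alpha(|x|)x$ on $\R^3$ has a symmetric derivative with eigenvalues in $[\alpha,C]$, and its second derivatives are $O(1/R)$. For small real $\sigma$, the map $x_j\mapsto x_j+\sigma\mathcal X(x_j)$, $j=1,2$, induces a unitary operator $U_\sigma$.

We use the following facts from Hunziker~\cite{Hunziker}. The operators $U_\sigma PU_\sigma^{-1}$ extend to an analytic family with domain $H^2$ on a complex disc $|\sigma|<\sigma_0$, where $\sigma_0$ depends only on the Lipschitz constant of $\mathcal X$. Let $\mathcal A$ be the space of entire functions on $\mathbb C^6$ which decay rapidly in all cones $|\im x|\le c|\re x|$ with $c<1$. Then $U_\sigma f$ is analytic in $\sigma$ for $f\in\mathcal A$, and $U_\sigma\mathcal A$ is dense. The space $\mathcal A$ does not depend on $\mathcal X$, and it is the space of analytic vectors in our definition of resonances.

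Fix a small absolute constant $\vartheta>0$, and let $\tilde P$ be the operator for $\sigma=i\vartheta$. With $J_j:=1+i\vartheta\,D\mathcal X(x_j)$, its sesquilinear form is
\begin{align}\label{eq:form}
 \la\tilde Pu,u'\ra={}&\frac12\sum_j\int J_j^{-2}h\nabla_ju\cdot h\nabla_j\bar u'+\int\tilde Vu\bar u'\notag\\
 &+\int O(h/R)\bigl(|h\nabla u||u'|+|u||h\nabla u'|+h|u||u'|\bigr).
\end{align}
We have $\re J_j^{-2}\ge\frac12$ and $-\im J_j^{-2}\ge\vartheta\alpha(r_j)$. Since $(\mathcal X(x_1)-\mathcal X(x_2))\cdot(x_1-x_2)\ge0$, the distorted repulsion has nonnegative real part and nonpositive imaginary part. The distorted attractions are $-2/((1+i\vartheta\alpha(r_j))r_j)$. Hence
$$
 \re\tilde V\ge-2/r_1-2/r_2,\qquad\im\tilde V\le C/R .
$$
The adjoint of $\tilde P$ is its complex conjugate. So a lower bound for $\|(\tilde P-z)u\|$ implies that $\tilde P-z$ is invertible.

The Coulomb attraction is not form bounded by $-h^2\Delta$ uniformly in $h$. We compensate for this by the weight $\ww:=h^2+\min(r_1,r_2,1)$.

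\begin{lemma}\label{lem:basic}
If $\|u\|=1$, $\re z\le0$ and $\|(\tilde P-z)u\|\le2$, then
$$
 \int\ww|h\nabla u|^2\le C,\qquad -\im\la\tilde Pu,u\ra\ge\frac\vartheta2\sum_j\int\alpha(r_j)|h\nabla_ju|^2-\frac CR .
$$
\end{lemma}

\pf Put $k_u:=\|\sqrt\ww\,h\nabla u\|$, and take the real part of~\eqref{eq:form} with $u'=\ww u$. Since $|\nabla\ww|\le1$ and $h\le\sqrt\ww$, the terms containing $\nabla\ww$ and the lower order terms are $O(k_u+1)$. Moreover $\ww/r_j\le1+h^2/r_j$, and Hardy's inequality gives $h^2\int|u|^2/r_j\le2h^2\|\nabla u\|\le2k_u$. So $k_u^2\le C(k_u+1)$, which is the first claim.

In particular $h\|h\nabla u\|\le C$. The second claim now follows from~\eqref{eq:form} with $u'=u$.\qed

The lemma shows that $\tilde P-z$ is invertible for $\re z\le0$ and $\im z>C/R$, with
\begin{equation}\label{eq:upper}
 \|(\tilde P-z)^{-1}\|\le\max\bigl(1,(\im z-C/R)^{-1}\bigr).
\end{equation}
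For such $z$ we have
\begin{equation}\label{eq:same}
 \la(P-z)^{-1}f,g\ra=\la(\tilde P-z)^{-1}U_{i\vartheta}f,U_{-i\vartheta}g\ra .
\end{equation}
This holds for $f,g\in\mathcal A$, and also for $f=g=\psi$, where $U_\sigma\psi=\psi$. Indeed, for $\re z\ll0$ it follows by analytic continuation in $\sigma$, and then we continue in $z$.

\subsection{Proof of Theorem~\ref{thm:res} modulo a key lemma}

\begin{lemma}\label{lem:key}
For each sufficiently small $\eps$ and all small $h$ there is an orthogonal projection $\Pi$, of rank at most $M:=C_\eps h^{-3}d^{-1/2}$ and commuting with complex conjugation, such that
$$
 \|(\tilde P-id\,\Pi-z)u\|\ge\eps d\,\|u\|\qquad\text{for all }|z+1|\le\eps d\text{ and }u\in H^2 .
$$
\end{lemma}

We fix $\eps$ so small that the lemma applies and that $z_*:=-1+i\eps d/20$ has imaginary part at least twice the number $C/R=C\eps^2d$ in~\eqref{eq:upper}. In the disc $|z+1|<\eps d$, the operator $\mathcal G(z):=(\tilde P-id\,\Pi-z)^{-1}$ is holomorphic with norm at most $1/(\eps d)$, and
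$$
 \tilde P-z=\bigl(1+id\,\Pi\mathcal G(z)\bigr)\mathcal G(z)^{-1}.
$$
Let $\mathcal D(z)$ be the determinant of $1+id\,\Pi\mathcal G(z)$ on the range of $\Pi$. At $z_*$, the inverse of this operator is $1-id\,\Pi(\tilde P-z_*)^{-1}$, which is bounded by~\eqref{eq:upper}. So $(\tilde P-z)^{-1}$ is meromorphic in the disc. By Cramer's rule, the function $\mathcal F(z):=\la(\tilde P-z)^{-1}\psi,\psi\ra$ satisfies
$$
 |\mathcal D|\le e^{CM},\qquad|\mathcal D\mathcal F|\le e^{CM},\qquad|\mathcal D(z_*)|\ge e^{-CM}.
$$
By~\eqref{eq:same}, $\mathcal F$ agrees with $\la(P-z)^{-1}\psi,\psi\ra$ in the upper half of the disc. Hence
\begin{equation}\label{eq:F}
 |\mathcal F(z)|\le\frac1{\im z},\qquad|\mathcal F(-1+it)|\ge\frac1t\Bigl(1-\frac\delta t\Bigr)
\end{equation}
there. The second inequality follows from $(-1-z)(P-z)^{-1}\psi=\psi-(P-z)^{-1}(P+1)\psi$.

Suppose that $\mathcal F$ has no pole in $|z+1|\le\varrho$, where $\delta\le\varrho\le\eps d/20$. Recall Cartan's estimate~\cite[Lecture 11]{Levin}: if $\varphi$ is holomorphic in $|z|\le2er$ with $\varphi(0)=1$ and $|\varphi|\le e^A$, and if $0<\eta\le1$, then $\log|\varphi|\ge-A\log(15e^3/\eta)$ in $|z|\le r$, outside discs whose radii sum to at most $\eta r$. We apply this to $\mathcal D/\mathcal D(z_*)$ around $z_*$, with $r=\eps d/10$ and $\eta r=\varrho/5$. Some circle around $-1$ with radius in $[\varrho/2,\varrho]$ misses the exceptional discs. The maximum principle then gives
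$$
 |\mathcal F|\le e^{M'}\quad\text{on }|z+1|\le\varrho/2,\qquad M':=CM\log(1/\delta).
$$
Put $t_0:=\varrho/M'$ and consider the domain $\{|z+1|<\varrho/2,\ \im z<t_0\}$. On the straight part of its boundary we have $|\mathcal F|\le1/t_0$. Seen from $-1+it$ with $0\le t\le t_0$, the circular part has harmonic measure at most $Ct_0/\varrho=C/M'$. Since $\log|\mathcal F|$ is subharmonic, we conclude that
$$|\mathcal F(-1+it)|\le C/t_0\qquad\text{for }0\le t\le t_0 .$$
If $t_0\ge2\delta$, then we compare this with~\eqref{eq:F} at $t=2\delta$ and get $t_0\le4C\delta$. In either case $\varrho\le C\delta M\log(1/\delta)$. This is a contradiction when the constant in the definition of $\varrho$ is large enough.

Thus $\mathcal F$ has a pole in $|z+1|\le\varrho$. It is a pole of $(\tilde P-z)^{-1}$ on the functions with the parity of $\psi$. Averaging over rotations and exchange preserves $\mathcal A$ and commutes with $U_\sigma$. By density, the pole therefore occurs in~\eqref{eq:same} for some S-functions $f,g\in\mathcal A$ of this parity. So it is a resonance.\qed

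\subsection{Proof of Lemma~\ref{lem:key}}

{\bf Step 1: the projection. }We use the coordinates $r_1,r_2$ and the angle $\phi\in[0,\pi]$ between the electrons. The volume density $r_1^2r_2^2\sin\phi$ is a product of log-concave functions. So on each coordinate box with sides $\ell_1,\ell_2,\ell_\phi$ we have the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
 \int|u-u_{\rm mean}|^2\le\int\ell_1^2|\partial_{r_1}u|^2+\ell_2^2|\partial_{r_2}u|^2+\ell_\phi^2|\partial_\phi u|^2,
\end{equation}
obtained by tensorizing the one-dimensional inequality~\cite{FNT}. We partition
$$
 \mathcal C:=\{\min(r_1,r_2)\le9,\ \max(r_1,r_2)\le2R\}
$$
into boxes with $\ell_\phi\le\eps h$ and $\ell_j\le\eps h\sqrt\ww$ throughout the box. For boxes contained in $\{r_j\ge2R_0\}$ we relax the condition on $\ell_j$ to $\ell_j\le\eps h\sqrt{r_j}$.

Let us count the boxes. The angle requires $O(1/h)$ intervals. The region $r_1\ge2R_0$ requires $O(\sqrt R/h)$ intervals in $r_1$ and $O(1/h)$ intervals in $r_2$, and similarly with the indices exchanged. The rest of the $(r_1,r_2)$-plane splits into $O(\log(1/h))$ L-shaped strips. On each of them $\ww$ is comparable to a constant, and the width is $O(\ww)$, so each strip requires $O(h^{-2})$ rectangles. The total number of boxes is thus at most
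$$C_\eps h^{-3}\bigl(\sqrt R+\log(1/h)\bigr)\le C_\eps h^{-3}d^{-1/2}.$$
Let $\Pi$ be the orthogonal projection onto the span of their indicator functions.

Suppose now that $\|u\|=1$, $|z+1|\le\eps d$ and $\|(\tilde P-id\,\Pi-z)u\|\le\eps d$. Taking the imaginary part of the scalar product with $u$ and using Lemma~\ref{lem:basic}, we get
\begin{equation}\label{eq:absorb}
 d\|\Pi u\|^2+\sum_j\int\alpha(r_j)|h\nabla_ju|^2\le C\eps d .
\end{equation}
Consequently $g:=(\tilde P+1)u$ satisfies $\|g\|\le C\sqrt\eps\,d$. We show that $u$ is small in each of three regions.

{\bf Step 2: the region $\mathcal C$. }There we have $\ww|\nabla u|^2\ge|\partial_\phi u|^2/81$. By~\eqref{eq:absorb}, the integral of $r_j|h\nabla_ju|^2$ over $\{2R_0\le r_j\le2R\}$ is at most $CR\eps d=C/\eps$. Summing~\eqref{eq:poincare} over the boxes and using Lemma~\ref{lem:basic}, we obtain
$$
 \int_{\mathcal C}|u|^2\le\|\Pi u\|^2+C\eps^2+\eps^2\cdot C/\eps\le C\eps .
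$$

{\bf Step 3: both electrons far from the nucleus. }Let $\chi$ be a Lipschitz function of $\min(r_1,r_2)$ which vanishes below $8$ and equals $1$ above $9$. On its support we have $\re\tilde V+1\ge\frac12$. The real part of~\eqref{eq:form} with $u'=\chi^2u$ then gives
\begin{equation}\label{eq:forbidden}
 \|\chi u\|+\|\chi h\nabla u\|\le C(h+\|g\|)\le Ch .
\end{equation}

{\bf Step 4: one electron escaping. }Put $u_1:=\chi_1(r_1/R)\chi_2(r_2)u$ with smooth cutoffs. Here $\chi_1$ vanishes below $1$ and equals $1$ above $2$, while $\chi_2$ equals $1$ below $9$ and vanishes above $10$. On the support of $u_1$ we have $\tilde P+1=\mathcal N+O(1/R)$, where
$$
 \mathcal N:=-\frac{h^2\Delta_{x_1}}{2(1+i\vartheta)^2}+\Bigl(-\frac{h^2}2\Delta_{x_2}-\frac2{r_2}+1\Bigr).
$$
The operator $\mathcal N$ is normal. The spectrum of its hydrogenic part avoids $(-d,d)$ by the hypothesis on the thresholds. The spectrum of its first part is a fixed non-real ray. Hence $\|\mathcal Nu_1\|\ge d\|u_1\|/C$.

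The commutator of $\mathcal N$ with $\chi_1$, applied to $u$, is $O(1/R)$ because $h\|h\nabla u\|\le C$. The commutator with $\chi_2$ is $O(h^2)$ by~\eqref{eq:forbidden}. Therefore
$$
 \|u_1\|\le\frac Cd\Bigl(\|g\|+\frac1R+h^2\Bigr)\le C\bigl(\sqrt\eps+\sqrt h\bigr).
$$
The same estimate holds with the electrons exchanged.

The regions of Steps 2, 3 and 4 cover $\R^6$. So $1=\|u\|^2\le C(\eps+h)$, which is impossible for small $\eps$ and $h$.\qed

\section{Frozen planet resonances}\label{sec:final}

\noindent\textbf{Proof of Theorem B: }By Theorem~\ref{thm:rot}, we may apply Theorem~\ref{thm:quasi} with $m=13$. The function $\psi_n$ and its image under exchange of the electrons have disjoint supports. Their normalized sum or difference $\psi_n^\pm$ therefore satisfies $\|(P+1)\psi_n^\pm\|=O(h_n^{13/2})$. We set
$$
 E_n:=-h_n^2,\qquad\Psi_n(x):=h_n^6\,\psi_n^\pm(h_n^2x).
$$
Since $S/h_n=\nu_n+O(1/n)$, we have $E_n=-S^2/\nu_n^2+O(n^{-4})$. Since $H$ is equivalent to $h^2P$, we have $\|(H-E_n)\Psi_n\|=O(n^{-17/2})$. The convergence to the time average is part of Theorem~\ref{thm:quasi}.\qed

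\noindent\textbf{Proof of Theorem A: }The distance from $-1$ to the thresholds $-2/(hN)^2$ is at least a constant times $h\,{\rm dist}(\sqrt2/h,\Z)$. Moreover, $\sqrt2/h_n=\sqrt2\,\nu_n/S+O(1/n)$. Under~\eqref{eq:good} we may therefore apply Theorem~\ref{thm:res} to $\psi_n^\pm$, with $d=h_n/(C\log n)$ and $\delta=Ch_n^{13/2}$. It yields a resonance of $P$ within $Ch_n^3(\log n)^{3/2}$ of $-1$. Multiplying by $h_n^2$, we obtain the resonance $z_n$ of $H^\pm$.

It remains to estimate the density. The numbers $\sqrt2\,\nu_n/S$ form an arithmetic progression with step $\sqrt2/S$. If the step is irrational, then the progression is equidistributed modulo $1$, and~\eqref{eq:good} holds with density $1$. By Theorem~\ref{thm:rot} the step lies strictly between $9/10$ and $1$. So if it is rational, then its denominator is at least $11$. For large $n$, condition~\eqref{eq:good} then fails in at most one residue class modulo this denominator.\qed

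\appendix
\section{Elementary integrals and inequalities}\label{app}

We use the notation of Section~\ref{sec:rot}.

\begin{lemma}\label{lem:mu}
The moments $\int\zeta^jd\mu$ for $j=0,1,2,3$ are $\frac{15}{16},\frac{67}{96},\frac{445}{768},\frac{259}{512}$. The $\mu$-mean of $(1+z_0\zeta)^{-2}$ is larger than $0.5062$ for $z_0=0.58$, and smaller than $0.4923$ for $z_0=0.61$. For $0.154\le a\le0.203$ and $0\le\zeta\le1$ we have
$$0.969\le(1+a\zeta)(1-\zeta/12)^2\le1.014 .$$
\end{lemma}

\pf The probability measure $\frac2\pi\sqrt{\zeta/(1-\zeta)}\,d\zeta$ has the moments $1,\frac34,\frac58,\frac{35}{64},\frac{63}{128}$. With $r:=\sqrt{1+z_0}$, it integrates $(1+z_0\zeta)^{-1}$ to $2/(r(1+r))$ and $(1+z_0\zeta)^{-2}$ to $r^{-3}$. So the mean in question is
$$
 \frac{16}{15\,r^3}\Bigl(1-\frac{2r+1}{12(1+r)^2}\Bigr),
$$
which we evaluate at the two points. For $a=0.154$, the polynomial in the last claim is decreasing in $\zeta$, and its value at $1$ exceeds $0.969$. For $a=0.203$, it is at most $1+0.0364\,\zeta-0.0254\,\zeta^2\le1.014$.\qed

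\begin{lemma}\label{lem:ineq}
For $0\le z\le0.61$ the following inequalities hold, with $\epsilon,\rho_1,\rho_2$ as in~\eqref{eq:rho}.
\begin{itemize}
\item[(i)] $z^2|F|/(2+z^2)\le0.036$ and $\ -0.08\le sF\le0.087$.
\item[(ii)] $0<\Lambda\le1$ and $\ -\frac18\le\epsilon\le\frac34$.
\item[(iii)] $a_*\Theta\le\rho_1\le0.32\,z$ with a constant $a_*>0.269$, $\ 0\le\rho_2\le\frac12$, and $\ z\rho_2\le0.026$.
\item[(iv)] $\exp(z^2/2)\le1+0.55\,z^2$. If $0.475\,z^2\le t\le z^2/2$, then
$$0.475\,z^2\le(1-e^{-t})(1+s^2)\le0.5255\,z^2 .$$
\end{itemize}
\end{lemma}

\pf The functions $F$ and $\Theta$ are increasing and vanish at $z_1:=\sqrt2-1$. For $z\le z_1$ we have $|F|\le|\Theta|\le1-2z$.

(i) For $z\ge z_1$ both expressions are increasing, and we evaluate them at $0.61$. For $z\le z_1$ we use $z^2(1-2z)/2\le1/54$ and $-sF=s(1-4s+2s^2)\le s(1-3.2\,s)\le0.08$.

(ii) The claim on $\Lambda$ is clear. The first summand of $\epsilon$ lies in $[0,0.506]$. The second one is at most $0.225$ and at least $-z(1-2z)\ge-\frac18$ for $z\le z_1$, and it is nonnegative for $z\ge z_1$.

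(iii) We have $\rho_1=a(z)\Theta$ with $a(z)=2z/((1+z)(2+z^2))$. The function $a$ is increasing, because its derivative has the sign of $2-z^2-2z^3$. So $\rho_1\ge a(z_1)\Theta$, and $a(z_1)>0.269$. The upper bound follows from $a(0.61)<0.32$ and $\Theta\le z$. Next, $\rho_2\le\Theta^2/(2(1+z)^3)\le\frac12$. For $z\le z_1$ this gives $z\rho_2\le z(1-2z)^2/(2(1+z)^3)$, which has the maximum $2/81$ at $z=\frac18$. For $z\ge z_1$ it gives $z\rho_2\le z(1+z)F^2/2$, which is increasing and below $0.026$ at $0.61$.

(iv) By convexity in $z^2$, it suffices to check the first claim at the endpoints. For the second claim we use
$$t(1-t/2)\le1-e^{-t}\le t/(1+t/2).$$
The lower bound then follows from $s^2\ge0.385\,z^2$ and $(1-0.2375\,z^2)(1+0.385\,z^2)\ge1$. The upper bound follows from $s^2-z^2/4\le0.051$, where the maximum is attained at $(1+z)^3=4$.\qed

\end{document}
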